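\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\vol}{\mathrm{vol}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}

\title{Irregular graphs on which the contact process dies out}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a counting condition under which the contact process on a graph of unbounded degree has a subcritical phase. We show that the process dies out at small infection rates whenever the number of subtrees through a vertex grows at most exponentially. This holds, for instance, if connected sets through that vertex have bounded average degree. We deduce that the critical rate is positive on the uniform infinite planar triangulation and quadrangulation, and on long-range percolation with any summable kernel in any dimension. We also settle the moment condition for extinction in a random environment on $\Z^d$, $d\geq2$. A sufficiently small $\beta$th moment of $\log(1+\lambda/\delta)$ forces extinction if and only if $\beta>d$. Klein's theorem of 1994 requires $\beta>4d^2$. \\

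\noindent \textbf{Key words.} contact process, unbounded degree, random planar maps, random environment, exposure sequence \\

\noindent \textbf{AMS subject classifications.} 60K35, 60K37, 05C80, 05C30
\end{abstract}

\section{Introduction}

In Harris' contact process \cite{harris}, each infected vertex of a graph $G$ recovers at rate $1$ and passes the infection along each incident edge at rate $\lambda$. There is a {\em critical rate} $\lambda_c(G)$ below which an infection started at one vertex almost surely dies out, and above which it may persist forever. It is classical that $\lambda_c(G)<\infty$ for every infinite, connected, locally finite graph, and that $\lambda_c(G)\geq1/\Delta$ if $G$ has maximum degree $\Delta$ (see \cite{liggettbook}). Without a bound on the degrees, deciding whether $\lambda_c(G)>0$ is much harder. A vertex of large degree $n$ keeps the infection alive for a time exponential in $n$, so the usual comparison with a branching random walk fails for every $\lambda>0$.

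This question arises for many natural random graphs. The first positive answers were given by M\'enard and Singh \cite{MS}, who used a multiscale analysis to treat random geometric graphs and Delaunay triangulations in $\mathbb{R}^d$. Their work left open Galton--Watson trees and uniform random planar maps, among other cases. For Galton--Watson trees, Huang and Durrett \cite{HD} showed that an exponential moment of the offspring law is necessary for $\lambda_c>0$, and Bhamidi, Nam, Nguyen and Sly \cite{BNNS} showed that it is sufficient. For long-range percolation on $\Z$ with edge probabilities of order $|x-y|^{-s}$, Can \cite{can} proved $\lambda_c>0$ for large $s$, and this was extended to $s>2$ in \cite{GHLM,JLM}. Each of these arguments depends on a Euclidean, tree-like or one-dimensional geometry. To our knowledge, the problem has remained open for planar maps and for general summable kernels.

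In this paper, we replace the geometry by a count of subtrees. The way we count comes from work of Aksoy and Horn \cite{AH} on a different problem, the strong connectivity of random orientations. They enumerate the subtrees of an irregular graph by {\em exposure sequences}, and observe that a weight exponentially small in the degree of a vertex pays for the choice of its children, however large that degree is.

Fix a vertex $o$. Let $t_k$ be the number of $k$-vertex subtrees of $G$ containing $o$, write $\vol(S)=\sum_{x\in S}\deg(x)$, and put
\[
\gamma(G)=\limsup_{k\to\infty}t_k^{1/k},\qquad
\kappa(G)=\limsup_{k\to\infty}\ \max\left\{\frac{\vol(S)}{k}:\ o\in S,\ |S|=k,\ S\text{ connected}\right\}.
\]

\begin{theorem}\label{main}
Let $G$ be an infinite, connected, locally finite graph. If $\lambda<1/\gamma(G)$, then for the contact process started from $o$, the extinction time and the number of vertices ever infected have finite expectation. Moreover $\gamma(G)\leq e\kappa(G)$, so that
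\[
\lambda_c(G)\geq\frac{1}{\gamma(G)}\geq\frac{1}{e\kappa(G)}.
\]
\end{theorem}

Thus, at the cost of a factor $e$, the maximum degree in the classical bound can be replaced by the largest average degree of a big connected set through $o$. Nothing is assumed about cycles, volume growth or symmetry. For a random graph it is enough to estimate the expectation of $t_k$, and this settles the cases mentioned above.

\begin{corollary}\label{cor}
The following hold almost surely.
\begin{enumerate}
\item[(a)] The uniform infinite planar triangulation (UIPT) has $\lambda_c\geq1/24$, and the uniform infinite planar quadrangulation (UIPQ) has $\lambda_c\geq1/18$.
\item[(b)] Join the pairs of a countable set independently, with probabilities $p_{xy}$ such that $\sum_yp_{xy}\leq D$ for all $x$. Then every infinite component has $\lambda_c\geq1/(eD)$.
\end{enumerate}
\end{corollary}

Part (b) includes every locally finite, translation invariant long-range percolation on $\Z^d$.

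An older form of the problem keeps the graph $\Z^d$ and makes the rates irregular. Each edge receives an infection rate distributed as a positive random variable $\lambda$, and each site a recovery rate distributed as a positive random variable $\delta$, all independently. For $d=1$, Liggett \cite{liggett} proved extinction when $\E\log\lambda<\E\log\delta$. For general $d$, Klein \cite{klein} proved extinction when $\log(1+\lambda)$ and $\log(1+1/\delta)$ have finite $\beta$th moments and
\begin{equation}\label{moment}
\E\left[\log^\beta(1+\lambda/\delta)\right]<\varepsilon
\end{equation}
for a small enough $\varepsilon$, provided that $\beta>2d^2\big(1+\sqrt{1+1/d}+1/(2d)\big)$. In the other direction, Andjel \cite{andjel} showed that no such statement holds for $\beta<d$ when $d\geq2$. We close this gap, including the endpoint.

\begin{theorem}\label{env}
Let $d\geq2$.
\begin{enumerate}
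\item[(a)] For every $\beta>d$ there is $\varepsilon=\varepsilon(d,\beta)>0$ such that, if \eqref{moment} holds, then in almost every environment the extinction time and the number of sites ever infected have finite expectation.
\item[(b)] For every $0<\beta\leq d$ and $\varepsilon>0$ there are rates satisfying \eqref{moment}, bounded away from $0$ and $\infty$, for which the process survives in almost every environment.
\end{enumerate}
\end{theorem}

Klein's theorem also covers unoriented percolation in $\Z^d\times\mathbb{R}$. Our proof of (a) uses the direction of time and does not apply to that model.

The link between the dynamics and the count is a reversible Markov chain on subtrees which dominates the contact process. When $G$ is itself a tree, this chain is not new. It is the comparison with an interval used on $\Z$ \cite{liggett}, it is a rooted version of the model studied by Puha \cite{puha}, and it underlies the delayed recoveries in \cite{BNNS}. Our observation is that the chain remains reversible on a graph with cycles if it records the edge by which each vertex entered.

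Section \ref{tools} fixes notation and states the results we quote. Section \ref{discussion} examines how sharp the two theorems are, and proves Theorem \ref{env}(b). Section \ref{proofs} contains the remaining proofs.

\section{Main Tools and Notation}\label{tools}

Graphs may have parallel edges but no loops. A {\em subtree} is a subgraph which is a tree, so different subtrees may have the same vertex set. We write $|T|$ for the number of vertices of $T$, $\T_k$ for the set of subtrees with $|T|=k$ containing $o$, and $\T=\bigcup_{k\geq1}\T_k$. These trees are rooted at $o$.

\begin{definition}[Aksoy and Horn \cite{AH}]
List the vertices of a rooted tree as $v_1,\dots,v_k$ in breadth-first order, using a fixed rule to order siblings. Its {\em exposure sequence} is $\pi=(\pi_1,\dots,\pi_k)$, where $\pi_i$ is the number of children of $v_i$.
\end{definition}

The entries of $\pi$ sum to $k-1$. The sequence determines the shape of the tree as a rooted plane tree, and the number of possible sequences is a Catalan number, at most $4^{k-1}$.

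We construct the contact process with positive rates $\lambda(f)$ and $\delta(x)$ from independent Poisson processes. Each vertex $x$ carries {\em recovery marks} at rate $\delta(x)$, and each edge $f$ carries {\em arrows} in each direction at rate $\lambda(f)$. An {\em infection path} moves forward in time, avoids recovery marks, and follows finitely many arrows. The infected set $\xi_t$ consists of the vertices $x$ for which such a path leads from $(o,0)$ to $(x,t)$. Let $\tau=\sup\{t:\xi_t\neq\emptyset\}$ and $R=\bigcup_t\xi_t$. The process {\em survives} if $\tau=\infty$ with positive probability, and on a connected graph this does not depend on $o$. Lowering recovery rates stochastically enlarges $\xi_t$. We use $P,E$ for the Poisson processes, and $\p,\E$ for a random graph or environment.

We quote three results. The first concerns greedy lattice animals.

\begin{theorem}[Martin \cite{martin}]\label{animal}
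For $d\geq2$ there is $c_d<\infty$ such that, if $(Y_x)_{x\in\Z^d}$ are i.i.d.\ and nonnegative, then almost surely
\[
\limsup_{k\to\infty}\ \frac1k\max_S\sum_{x\in S}Y_x\leq c_d\int_0^\infty\p(Y_0>t)^{1/d}\,dt,
\]
where $S$ ranges over the connected $k$-sets containing the origin.
\end{theorem}

\begin{theorem}[Liggett, Schonmann and Stacey \cite{LSS}]\label{lss}
For every $\Delta$ and $\rho<1$ there is $\rho'<1$ with the following property. Suppose that events are indexed by the vertices of a countable graph of maximum degree at most $\Delta$. Suppose that each has probability at least $\rho'$ and is independent of the family indexed by its non-neighbors. Then their indicators stochastically dominate independent indicators of mean $\rho$.
\end{theorem}

A planar map is {\em rooted} if it has a distinguished oriented edge. By the UIPT we mean the local limit, as $N\to\infty$, of the uniform rooted loopless (type II) triangulation of the sphere with $N$ vertices \cite{AS}. The UIPQ is the local limit of the uniform rooted quadrangulation of the sphere with $n$ faces \cite{krikun}. In the next statement, polygons have a simple boundary and are rooted on it.

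\begin{theorem}[see \cite{AS} and \cite{BG}]\label{enum}
The number of loopless triangulations of a $(j+2)$-gon with $n$ inner vertices, and the number of quadrangulations of a $2m$-gon with $n$ inner faces, are respectively
\[
\phi_{n,j}=\frac{2^{n+1}(2j+1)!\,(2j+3n)!}{(j!)^2\,n!\,(2j+2n+2)!},\qquad
q_{n,m}=\frac{3^{n-m}\,(3m)!\,(2n+m-1)!}{m!\,(2m-1)!\,(n-m+1)!\,(n+2m)!}.
\]
\end{theorem}

Opening the root edge into a $2$-gon shows that the two families of maps of the sphere have sizes $\phi_{N-2,0}$ and $q_{n,1}$.

\section{Discussion of Theorems \ref{main} and \ref{env}}\label{discussion}

We first test Theorem \ref{main} on some familiar graphs. On the $\Delta$-regular tree, $\kappa=\Delta$, and at least $(\Delta-2)k$ edges leave any set of $k$ vertices. Hence $|\xi_t|$ dominates a supercritical branching process once $\lambda>1/(\Delta-2)$. So the bound $1/(e\kappa)$ is asymptotically sharp up to the factor $e$.

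On a Galton--Watson tree with offspring variable $\zeta$, summing over exposure sequences gives, for every $\theta>0$,
\[
\E t_k=\sum_\pi\prod_{i=1}^k\E\binom{\zeta}{\pi_i}\leq\theta^{1-k}\left(\E(1+\theta)^\zeta\right)^k.
\]
Thus $\gamma<\infty$ almost surely when $\zeta$ has an exponential moment, which recovers the result of \cite{BNNS} quoted above. By \cite{HD}, the condition $\gamma<\infty$ is therefore also necessary for $\lambda_c>0$ in this family. We make no claim that it is necessary for all graphs.

Other families need no exponential moment. Attach an i.i.d.\ number of pendant leaves to each site of $\Z^d$, $d\geq2$. If this number has a finite moment of some order greater than $d$, then Theorem \ref{animal} gives $\kappa<\infty$.

We now turn to Theorem \ref{env}(b). We will add slowly recovering sites in many layers, on widely separated scales. A path that deviates by a small angle $\eta$ to visit the sites of a new layer is lengthened by a fraction of order only $\eta^2$. This lets each layer lower the cost of travel by $\eta^2$ while adding only $O(\eta^{d+1})$ to the $d$th moment.

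Fix $d\geq2$ and a constant infection rate $\lambda>0$. A {\em field} is an i.i.d.\ family $H=(H_x)_{x\in\Z^d}$ of bounded nonnegative variables, and it defines recovery rates $\delta(x)=e^{-H_x}\leq1$. Let $|\cdot|$ be the Euclidean norm, and let $s\geq\sqrt d$. An {\em attempt} from $x$ to $y\neq x$, begun at time $t$, succeeds if some infection path from $(x,t)$ reaches $y$ by time $t+s|x-y|$ while staying within distance $s|x-y|$ of $x$. Write $e^{-C_s(x,y)}$ for its probability of success, given the field. Attempts in disjoint time intervals are independent.

In one unit of time, a given edge carries an arrow in a given direction, with no recovery mark at either end, with probability at least $e^{-2}(1-e^{-\lambda})$. Following a shortest lattice path gives
\begin{equation}\label{crude}
C_s(x,y)\leq m_0|x-y|,\qquad m_0=\sqrt d\,\big(2-\log(1-e^{-\lambda})\big).
\end{equation}
We say that the field has {\em cost at most $m$} if, for some $s$,
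\[
\p\big(C_s(0,x)>m|x|\big)\to0\quad\text{as }|x|\to\infty.
\]

\begin{example}\label{layer}
Given a field $H$, {\em select} each site with probability $p$, independently of the other sites and of $H$. Replace $H_x$ by $\max(H_x,h)$ at the selected sites. We call this adding a {\em $(p,h)$-layer}. The result is a field, and its $d$th moment exceeds that of $H$ by at most $ph^d$.
\end{example}

\begin{proposition}\label{step}
There is $K=K(d,\lambda)>1$ such that the following holds for $0<\eta<1$ and $K\eta^2\leq m\leq m_0$. To any field of cost at most $m$ one can add a layer with $ph^d=K^d\eta^{d+1}$ so that the new field has cost at most $m-\eta^2$.
\end{proposition}

\begin{proof}
Let $s$ be as in the definition of cost. Throughout, $C_s$ refers to the old field. Choose numbers $\epsilon_L>0$, tending to $0$ as $L\to\infty$, such that $\p(C_s(0,z)>m|z|)\leq\epsilon_L$ for $|z|\geq L$. For large $L$, take
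\[
p=\eta^{1-d}L^{-d},\qquad h=K\eta^2L.
\]

Given a distant site $x$, let $u=x/|x|$ and $n=\lfloor|x|/(2L)\rfloor$. For $1\leq i\leq n$, consider the cylinder
\[
Q_i=\{z\in\Z^d:\ (2i-1)L\leq z\cdot u<2iL,\ \ |z-(z\cdot u)u|\leq\eta L\}.
\]
For large $L$ we have $|Q_i|\geq c\eta^{d-1}L^d$, with $c>0$ depending only on $d$. So the indicators $I_i$ that $Q_i$ contains a selected site are independent, with means at least $b=1-e^{-c}$. Set $K=8(m_0+2)/b$.

Let $z_i$ be the first selected site of $Q_i$ in lexicographic order, or the first site if none is selected. For $1\leq i<n$, let $r_i=|z_{i+1}-z_i|$. The component $l_i$ of $z_{i+1}-z_i$ along $u$ lies in $[L,3L]$, and the orthogonal component has length at most $2\eta L$. Hence $r_i\leq l_i+2\eta^2L$, and so
\begin{equation}\label{length}
L\leq r_i\leq5L,\qquad\sum_{i=1}^{n-1}r_i\leq(1+\eta^2)|x|.
\end{equation}

We send the infection through $0,z_1,\dots,z_n,x$ in the new field, allowing time $e^h$ for each passage. For large $L$, this leaves room for at least $e^{h/2}$ consecutive attempts. If $z_i$ is selected, it has no recovery mark during this time with probability at least $e^{-1}$. Given that, the attempts from $z_i$ are still independent and no less likely to succeed. Since $1-e^{-v}\geq e^{-1}\min(1,v)$ for $v\geq0$, the passage from $z_i$ to $z_{i+1}$ succeeds with probability at least $e^{-W_i}$, where
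\[
W_i=2+\max\Big(C_s(z_i,z_{i+1})-\tfrac h2I_i,\ 0\Big).
\]
When $I_i=0$, a single attempt gives this bound. Let $B_i$ be the indicator that $C_s(z_i,z_{i+1})>mr_i$. As $mr_i\geq h$, it follows from \eqref{crude} and \eqref{length} that
\[
W_i\leq2+mr_i-\tfrac h2I_i+5m_0LB_i.
\]

Given the selected sites, each $B_i$ has mean at most $\epsilon_L$, and $B_i,B_j$ are independent when $|i-j|>10s$. By Chebyshev's inequality, $\sum_{i<n}I_i\geq bn/2$ and $\sum_{i<n}B_i\leq2\epsilon_Ln$ with probability tending to $1$ as $|x|\to\infty$. The first and last passages have length at most $5L$, so each succeeds with probability at least $e^{-5m_0L}$. By the strong Markov property at the successive arrival times, the whole journey succeeds with probability at least $e^{-W}$, where $W=10m_0L+\sum_{i<n}W_i$. On the event just described,
\[
\frac{W}{|x|}\leq m(1+\eta^2)-\frac{bK\eta^2}{8}+\frac1L+5m_0\epsilon_L+o(1)
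\leq m-2\eta^2+\frac1L+5m_0\epsilon_L+o(1).
\]
Fix $L$ so large that also $1/L+5m_0\epsilon_L<\eta^2$. The journey takes time at most $(n+1)e^h$ and stays within distance $|x|+L+5sL$ of the origin. It is therefore a successful attempt for a suitable constant $s'$ in place of $s$, and the new field has cost at most $m-\eta^2$.
\end{proof}

Once the cost is small, one more layer makes the process survive.

\begin{proposition}\label{survive}
For all $\lambda>0$ and $\varepsilon>0$ there is a field with $\E H_0^d<\varepsilon$ for which the process survives in almost every environment.
\end{proposition}

\begin{proof}
Start from $H=0$, which has cost at most $m_0$, and apply Proposition \ref{step} at most $m_0\eta^{-2}$ times. This gives a field of cost at most $m=K\eta^2$ whose $d$th moment is at most $m_0K^d\eta^{d-1}$. Let $s$ and $C_s$ refer to this field.

Fix $A$ so large that independent percolation on $\Z^d$, keeping each site and each edge with probability $1-e^{-A}$, has an infinite cluster. For a large integer $L$, add a layer with $p=AL^{-d}$ and $h=12\sqrt d\,mL$. The $d$th moment is now at most
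\[
m_0K^d\eta^{d-1}+A(12\sqrt d\,K\eta^2)^d.
\]
Since $d\geq2$, this is less than $\varepsilon$ for small $\eta$, whatever $L$ is.

For $v\in\Z^d$, choose a site $z_v$ in the cube $2Lv+\{0,\dots,L-1\}^d$ by the same rule as before. Call $v$ open if $z_v$ is selected. These events are independent and have probability at least $1-e^{-A}$. Call an edge $vv'$ open if $C_s(z_v,z_{v'})$ and $C_s(z_{v'},z_v)$ are both at most $h/4$. We have $L\leq|z_v-z_{v'}|\leq3\sqrt d\,L$. So, given the selected sites, each edge is open with probability tending uniformly to $1$ as $L\to\infty$, and the range of dependence is bounded in terms of $s$ and $d$. By Theorem \ref{lss}, for large $L$ there is almost surely an infinite self-avoiding path $v_0,v_1,\dots$ of open sites and edges. Fix such an environment and put $y_i=z_{v_i}$.

Let $\ell=e^{3h/4}$. For $0\leq i\leq k$, make $\lceil e^{h/2}\rceil$ consecutive attempts from $y_i$ to $y_{i+1}$ during $[k\ell,(k+1)\ell]$, which is possible for large $L$. Call $(i,k)$ {\em good} if one of them succeeds and $y_i$ has no recovery mark in $[(k-1)\ell,(k+1)\ell]$. This fails with probability at most $\exp(-e^{h/4})+2e^{-h/4}$. Since the $v_i$ are distinct, these events have a dependency graph whose degrees are bounded independently of $L$.

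By Theorem \ref{lss}, for large $L$ the good pairs dominate a supercritical oriented site percolation with steps $(i,k)\to(i,k+1)$ and $(i,k)\to(i+1,k+1)$. So with positive probability an infinite good path starts at $(0,0)$. For the process started from $y_0$, induction shows that $y_i$ is infected at time $k\ell$ for every $(i,k)$ on that path.
\end{proof}

Theorem \ref{env}(b) follows. Indeed, $\log(1+\lambda e^{H_0})\leq\lambda+H_0$, so for $\beta\leq d$ the left side of \eqref{moment} is at most $(\E(\lambda+H_0)^d)^{\beta/d}$. By Proposition \ref{survive}, this can be made arbitrarily small while the process survives.

\section{Proofs of the Extinction Results}\label{proofs}

The argument has two steps. We first bound the lifetime of the infection by a weighted sum over subtrees, and then estimate that sum through exposure sequences. For $T\in\T$, let
\[
w(T)=\prod_{f\in E(T)}\lambda(f)\prod_{x\in V(T)}\frac1{\delta(x)}.
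\]

\begin{lemma}\label{chain}
On any locally finite graph with positive rates,
\[
E\tau\leq\sum_{T\in\T}w(T),\qquad E|R|\leq\sum_{T\in\T}w(T)\sum_{x\in V(T)}\delta(x).
\]
\end{lemma}

\begin{proof}
An infection path uses finitely many edges, so $\tau$ and $R$ are increasing limits of their analogues on finite subgraphs. We may therefore assume that $G$ is finite.

Using the same arrows and marks as $\xi_t$, define a process $T_t$ in $\T\cup\{\emptyset\}$, with $T_0=\{o\}$, by the following rules.
\begin{itemize}
\item At an arrow along an edge $f$ from $x\in V(T_t)$ to $y\notin V(T_t)$, add $f$ and $y$ to the tree.
\item At a recovery mark at a vertex of $T_t$ with no children, delete that vertex, together with the edge to its parent if it has one.
\end{itemize}
All other arrows and marks are ignored. We claim that $\xi_t\subseteq V(T_t)$ for all $t$. If the inclusion holds just before an arrow infects $y$, then the arrow starts in the tree, so $y$ is in the tree afterwards. A vertex leaves the tree only at one of its own recovery marks, after which it is not in $\xi_t$. So every transition preserves the inclusion.

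Now let $T_t$ jump from $\emptyset$ to $\{o\}$ at rate $1$. It becomes an irreducible finite Markov chain. Put $w(\emptyset)=1$. If $T'$ arises from $T$ by adding an edge $f$ and a leaf $y$, then $T\to T'$ has rate $\lambda(f)$ and $T'\to T$ has rate $\delta(y)$. We have
\[
w(T)\lambda(f)=w(T')\delta(y),\qquad w(\emptyset)=w(\{o\})\delta(o).
\]
There are no other transitions, so $w$ is a reversible measure.

The expected times spent in the states during one cycle of an irreducible finite chain are proportional to its stationary measure. Here a cycle runs from $\{o\}$ to $\emptyset$ and then waits there for a time of mean $1=w(\emptyset)$. Hence the expected time spent in $T$ before reaching $\emptyset$ is exactly $w(T)$. Summing over $T$ gives the first bound.

Likewise, the expected time for which $x$ is infected is at most $\sum_{T\ni x}w(T)$. It is also at least $P(x\in R)/\delta(x)$. Multiplying by $\delta(x)$ and summing over $x$ gives the second bound.
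\end{proof}

The next lemma is a weighted form of the enumeration in \cite{AH}. When $a$ is constant, the factor $\prod_xe^{-a(x)}$ is exponentially small in the volume, as it is there.

\begin{lemma}\label{expose}
Let $a(f)\geq0$ be weights on the edges of a countable graph, not necessarily locally finite. Suppose that $a(x):=\sum_{f\ni x}a(f)$ is finite for all $x$. Then for every $k$,
\[
\sum_{T\in\T_k}\ \prod_{f\in E(T)}a(f)\prod_{x\in V(T)}e^{-a(x)}\leq1.
\]
\end{lemma}

\begin{proof}
Order siblings by a fixed enumeration of the edges of the graph. For $T\in\T_k$, let $F_i$ be the set of edges from $v_i$ to its children, so that $|F_i|=\pi_i$. The sets $F_1,\dots,F_k$ determine $T$, and $F_1,\dots,F_{i-1}$ already determine $v_i$. Our sum is therefore
\[
\sum_{\pi_1}\sum_{|F_1|=\pi_1}\ \cdots\ \sum_{\pi_k}\sum_{|F_k|=\pi_k}\ \prod_{i=1}^k\Big(e^{-a(v_i)}\prod_{f\in F_i}a(f)\Big),
\]
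where $F_i$ ranges over the sets of edges at $v_i$ for which $F_1,\dots,F_i$ extends to a tree in $\T_k$. For any vertex $v$, summing over all sets $F$ of edges at $v$ gives
\[
\sum_{j\geq0}\ \sum_{|F|=j}e^{-a(v)}\prod_{f\in F}a(f)\leq e^{-a(v)}\sum_{j\geq0}\frac{a(v)^j}{j!}=1.
\]
This bound does not depend on $v$, so we may apply it successively for $i=k,k-1,\dots,1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Here $w(T)=\lambda^{|T|-1}$. By Lemma \ref{chain}, both $E\tau$ and $E|R|$ are at most $\sum_kk\,t_k\lambda^{k-1}$, which is finite if $\lambda<1/\gamma(G)$.

Next let $\kappa'>\kappa(G)$. For large $k$, the vertex set of every $T\in\T_k$ has volume at most $\kappa'k$. Lemma \ref{expose} with $a(f)=1/\kappa'$ then gives $t_k(\kappa')^{1-k}e^{-k}\leq1$. Hence $\gamma(G)\leq e\kappa'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (b), apply Lemma \ref{expose} to the complete graph on the given set, with $a(xy)=p_{xy}/D$. Since $a(x)\leq1$, we obtain $\E t_k\leq e^kD^{k-1}$. By Markov's inequality and the Borel--Cantelli lemma, $\gamma\leq eD$ almost surely, simultaneously for all choices of $o$. Theorem \ref{main} now applies.

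For (a), let $f_0$ be the root edge, directed from $o$ to $o'$. Let $u_m$ be the number of subtrees with $m$ edges that contain $f_0$. Given $T\in\T_k$, add $f_0$ if $o'\notin V(T)$, and otherwise replace the edge from $o'$ to its parent by $f_0$. This shows that
\begin{equation}\label{rootedge}
t_k\leq u_k+\deg(o')\,u_{k-1}.
\end{equation}

To estimate $u_m$, we use the known operation of cutting a map open along a tree; see Fredes and Sep\'ulveda \cite{FS}. In a finite map of the sphere, slit a subtree counted by $u_m$ along all its edges. Each of its $2m$ corners becomes a separate vertex, so we obtain a triangulation or quadrangulation of a $2m$-gon, with no new loops. Root it at the copy of $f_0$ on a fixed side.

Record also the exposure sequence of the subtree, ordering siblings by the planar embedding and starting from $f_0$. This sequence determines which boundary edges must be glued together, so the map and the subtree can be recovered. There are at most $4^m$ sequences. Since $u_m$ depends only on a ball of fixed radius about the root, Fatou's lemma lets us pass to the local limit. \\

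\noindent{\bf Case 1}: The UIPT.

If the map has $N$ vertices, the polygon has $N-m-1$ inner vertices. By Theorem \ref{enum}, as $n\to\infty$,
\[
\frac{\phi_{n+1,0}}{\phi_{n,0}}\to\frac{27}2,\qquad
\frac{\phi_{n,j}}{\phi_{n,0}}\to(2j+1)\binom{2j}{j}\Big(\frac94\Big)^j\leq(2j+1)9^j.
\]
Taking $j=2m-2$, we find
\[
\E u_m\leq4^m\lim_{N\to\infty}\frac{\phi_{N-m-1,2m-2}}{\phi_{N-2,0}}
\leq4^m(4m-3)\,9^{2m-2}\Big(\frac2{27}\Big)^{m-1}\leq m\,24^m.
\]

\noindent{\bf Case 2}: The UIPQ.

The polygon has as many inner faces as the map has faces. Using Theorem \ref{enum} and $\binom{3m}m\leq(27/4)^m$,
\[
\E u_m\leq4^m\lim_{n\to\infty}\frac{q_{n,m}}{q_{n,1}}
=4^m\cdot\frac m3\binom{3m}m\Big(\frac23\Big)^{m-1}\leq m\,18^m.
\]

By \eqref{rootedge} and the Borel--Cantelli lemma, almost surely $\gamma\leq24$ in Case 1 and $\gamma\leq18$ in Case 2. Theorem \ref{main} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{env}(a)]
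We first arrange that the recovery rates are bounded. Choose $\delta_0$ with $\p(\delta\leq\delta_0)\geq1/2$. By independence, \eqref{moment} implies $\E\log^\beta(1+\lambda/\delta_0)\leq2\varepsilon$. Replacing each $\delta(x)$ by $\min(\delta(x),\delta_0)$ only enlarges the infection. So we may assume that
\[
\delta\leq\delta_0\qquad\text{and}\qquad\E\log^\beta(1+\lambda/\delta)\leq3\varepsilon.
\]

Let $M=2de^3$, and for $x\in\Z^d$ put
\[
Y_x=\max\Big(0,\ \max_{f\ni x}\log\frac{M\lambda(f)}{\delta(x)}\Big).
\]
A union bound over the $2d$ edges at $x$ and Markov's inequality give
\[
\int_0^\infty\p(Y_x>t)^{1/d}\,dt\leq(6d\varepsilon)^{1/d}\int_0^\infty\log^{-\beta/d}(1+e^t/M)\,dt.
\]
The last integral is finite because $\beta>d$. Choose $\varepsilon$ so that the right side is less than $1/(2c_d)$.

The variables $Y_x$ are i.i.d.\ over the even sites, and also over the odd sites. Extend each of these two families to an i.i.d.\ family on $\Z^d$ and apply Theorem \ref{animal} to both. We conclude that almost surely, for all large $k$ and all $T\in\T_k$,
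\[
\sum_{x\in V(T)}Y_x\leq k.
\]
Pairing each vertex other than $o$ with the edge to its parent, we get $w(T)\leq\delta(o)^{-1}M^{1-k}e^k$ for these trees. Lemma \ref{expose} with $a(f)=1/(2d)$ gives $t_k\leq(2de)^k$. Therefore, for all large $k$,
\[
\sum_{T\in\T_k}w(T)\leq\frac{M}{\delta(o)}\,e^{-k}.
\]
As $\delta\leq\delta_0$, both sums in Lemma \ref{chain} converge, so $E\tau$ and $E|R|$ are finite in almost every environment.
\end{proof}

\end{document}
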